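\documentclass{amsart}
\usepackage{amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uloc}{\mathrm{uloc}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lto}{\rightsquigarrow}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{KdV is wellposed without decay at infinity}
\author{Claude}
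\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Korteweg--de Vries equation on the line is globally well-posed in a translation-invariant space that contains $H^{-1}(\R)$ but imposes neither decay nor periodicity. This space contains all bounded H\"older continuous functions and the uniformly local Sobolev spaces $H^\sigma_\uloc$ for every $\sigma>0$. The range is sharp: well-posedness fails at $\sigma=0$, and even in the uniform norm. Earlier global results for general bounded data required many derivatives.

We also show that distributional solutions are unique in $L^\infty_tL^2_\uloc$. When $\sigma>\frac32$, solutions remain bounded on compact time intervals and spatial almost periodicity persists.
\end{abstract}

\maketitle

\section{Introduction}

The Korteweg--de Vries equation
\begin{equation}\label{KdV}\tag{KdV}
\partial_t q=-q'''+6qq'
\end{equation}
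describes the propagation of long, real-valued waves. Its well-posedness theory has been developed mainly for data that decay or are periodic, and in these two settings the optimal Sobolev results are known. Killip and Vi\c{s}an \cite{KV} proved global well-posedness in $H^{-1}(\R)$. Kappeler and Topalov \cite{KT} had done so in $H^{-1}(\R/\mathbb Z)$. Molinet \cite{Mol1,Mol2} showed that neither exponent can be lowered.

The purpose of this paper is to remove the decay hypothesis from the theorem of \cite{KV} on the line. For a general wave train, all the conserved quantities are infinite. Moreover, waves of frequency $N$ travel at speed about $N^2$, so an observer at the point $y$ may receive, in unit time, all such waves from an interval of length $N^2$ around $y$. We shall assume only that the total $H^{-1}$ mass that can reach an observer in this way is finite, uniformly in $y$. Below, $N$ runs over $1,2,4,\ldots$ and $P_N$ are the Littlewood--Paley projections.

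\begin{definition}
For $s\geq-1$, let $X^s$ be the space of real tempered distributions for which
\begin{equation}\label{Xs}
\|q\|_{X^s}^2:=\sup_{y\in\R}\ \sum_N N^{2s}\int_\R |P_Nq(x)|^2\Bigl\langle\frac{x-y}{N^2}\Bigr\rangle^{-4}dx
\end{equation}
is finite, with the series converging uniformly in $y$. A set $Q\subset X^s$ is \emph{equicontinuous} if the convergence is also uniform for $q\in Q$. We write $q_n\lto q$ if $\{q_n\}$ is bounded and equicontinuous in $X^{-1}$ and $q_n\to q$ as distributions.
\end{definition}

Let $H^s_\uloc$ denote the distributions that belong to $H^s$ on unit intervals, with uniform bounds. We will see that
\begin{equation}\label{embed}
H^s(\R)+H^\sigma_\uloc\subset X^s\subset H^s_\uloc\qtq{whenever}\sigma>s+1.
\end{equation}
Schwartz functions are not norm dense in $X^{-1}$, but every element is their limit in the sense $\lto$. Our main result is the following.

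\begin{theorem}[Global well-posedness]\label{T:main}
The solution map of \eqref{KdV} has a unique extension from Schwartz space to a map $\Phi:\R\times X^{-1}\to X^{-1}$ such that $\Phi(t_n,q_n)\lto\Phi(t,q)$ whenever $t_n\to t$ and $q_n\lto q$. It has the group property and commutes with translations. For every $s\geq-1$, the map $\Phi:\R\times X^s\to X^s$ is jointly continuous in norm. Each orbit belongs to $L^2_\loc(\R\times\R)$, solves \eqref{KdV} in the sense of distributions, and obeys
\begin{equation}\label{growth}
\|\Phi(t,q)\|_{X^{-1}}\lesssim\langle t\rangle^{C}\bigl(1+\|q\|_{X^{-1}}\bigr)^3
\end{equation}
for an absolute constant $C$.
\end{theorem}

By continuity, $\Phi$ agrees on $H^{-1}(\R)$ with the flow of \cite{KV}. For non-decaying data, we obtain the following. Here $C^\sigma$ is the space of bounded H\"older functions.

\begin{corollary}\label{C:bounded}
Let $\sigma>0$ and let $q$ belong to $H^\sigma_\uloc$ or to $C^\sigma$. Then $q$ has a global solution, which lies in $C(\R;H^s_\uloc)$ for all $s<\sigma-1$. If $\sigma>\frac32$, the solution is continuous and bounded on $[-T,T]\times\R$ for every $T$. If, in addition, $q$ is Bohr almost periodic, then so is $\Phi(t,q)$ for every $t$.
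\end{corollary}

For $s\geq0$, the well-posedness in Theorem~\ref{T:main} is unconditional:

\begin{theorem}[Uniqueness]\label{T:unique}
Let $q$ be a distributional solution to \eqref{KdV} on an open time interval containing $0$. Suppose that $t\mapsto q(t)$ is bounded in $L^2_\uloc$ and continuous in the sense of distributions. Then $q$ is the only such solution with initial data $q(0)$. If $q(0)\in X^{-1}$, then $q(t)=\Phi(t,q(0))$.
\end{theorem}

Let us compare these results with earlier work. Much of the literature on non-decaying data assumes some structure. For quasiperiodic data, there are local results \cite{Schippa,Tsugawa}, and global results under smallness or spectral hypotheses \cite{BDGL,DG}. One-sided singular data are treated in \cite{GRR} and white noise in \cite{KMV}. Laurens \cite{L1,L2} proved well-posedness for $H^{-1}(\R)$ perturbations of regular background solutions, including smooth periodic and step-like ones. By \eqref{embed}, Theorem~\ref{T:main} allows the background to be any element of $H^\sigma_\uloc$ with $\sigma>0$.

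The closest results that assume no structure come from Kotani's construction of the flow through Sato theory \cite{Kotani}, which covers smooth ergodic data. As reported in \cite{KKZ}, S.~Zhang extended it to all data with sufficiently many bounded derivatives. Kong, Kotani, and Zhang \cite{KKZ} also admit certain unbounded data; their hypotheses for \eqref{KdV} call for at least twelve derivatives. Thus we claim no novelty for smooth bounded data. What is new is the passage to every positive regularity, within a flow-invariant space containing $H^{-1}(\R)$. In a different direction, Chapouto, Correia, and Ramos \cite{CCR} go below the $H^{-1}$ scale for decaying data by means of a gauge transform.

Theorem~\ref{T:unique} extends the uniqueness theorems of Zhou \cite{Zhou} in $L^2(\R)$ and of Chapouto, Killip, and Vi\c{s}an \cite{CKV} in $L^\infty$. For uniqueness in $H^{-1}(\R)$, see \cite{KKL,Ouyang}. In \cite{CKV}, a local bounded solution is built whose data is the sum of two incommensurate square waves, and its global existence is left open. Our results continue it for all time, though we do not show that it stays bounded.

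Two features of \cite{KV} are not retained. The bound \eqref{growth} is not uniform in time. Also, the periodic elements of $X^{-1}$ are locally square integrable, so we do not recover the theorem on the circle at negative regularity.

The proof has two parts. The first is an a priori bound, based on a variant of the microscopic conservation law of \cite{KV}. We combine this law at finitely many values of the spectral parameter so as to isolate frequencies near $N$, and we integrate it over a window of length $N^2$. The quadratic terms can then be handled by Gronwall's inequality, while all other terms gain a factor $N^{-1/2}$. Combinations of several spectral parameters appear in \cite{KVZ}. Klaus \cite{Klaus} recently used them, together with large windows, for the defocusing cubic NLS with bounded data. Windows whose length depends on the frequency are used in \cite{HG,MMT}.

The second part controls differences of solutions, and here we do not use commuting flows. From the transfer matrices of two solutions with the same data, we build an entire function of the spectral parameter. Local smoothing shows that it decays outside a narrow sector, so it vanishes by the Phragm\'en--Lindel\"of principle. This adapts to the time variable a device familiar from the Borg--Marchenko theorem; see \cite{Ben}.

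\subsection{Sharpness}
One would most like to have well-posedness in $H^{-1}_\uloc$, which contains both spaces treated in \cite{KV}, or at least in $L^\infty$. Both statements are false.

\begin{theorem}[Ill-posedness]\label{T:ill}
Fix $\chi\in C^\infty_c(\R)$ with $\chi(0)=1$. There are Schwartz solutions $q_n$ to \eqref{KdV} such that, for every $p>2$,
\[
\|q_n(0)\|_{L^\infty}+\sum_N\|P_Nq_n(0)\|_{L^\infty}^p\to0,\qtq{yet}\int\chi(x)q_n(1,x)\,dx\to\infty.
\]
\end{theorem}

Thus the solution map has no continuous extension to $H^\sigma_\uloc$ for any $\sigma\leq0$, even as a map into distributions. Since $B^0_{\infty,2}\subset X^{-1}$, we also find that data in the Besov space $B^0_{\infty,p}$ are admissible exactly when $p\leq2$. The proof combines dispersive focusing (cf. \cite{BS,CKV}) with the lack of weak continuity of the Miura map exploited in \cite{Mol1}. It also shows that the exponents $\sigma-1$ and $\frac32$ in Corollary~\ref{C:bounded} cannot be improved, except possibly for the endpoints.

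\subsection{Notation and preliminaries}
Besides textbook analysis, we use one known result: real Schwartz data lead to unique global solutions, smooth in time with values in Schwartz space, both for \eqref{KdV} and for the defocusing mKdV equation \eqref{mKdV}; see \cite{Kato}.

Primes denote $x$ derivatives, $D=-i\partial_x$, and $\langle x\rangle=(1+x^2)^{1/2}$. The letters $K,L,M,N,\Lambda$ denote dyadic numbers $\geq1$. We set $P_{\leq N}=\varphi(D/N)$, where $\varphi$ is smooth, even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Then $P_1=P_{\leq1}$, and $P_N=P_{\leq N}-P_{\leq N/2}$ for $N\geq2$. For $R\geq1$, we write
\[
\|f\|_{p,R}:=\sup_y\|f\|_{L^p([y,y+R])}.
\]

Let $\Omega:=\{\kappa\in\C:|\kappa|\geq1,\ |\Re\kappa|\geq|\kappa|/4\}$. For $\kappa\in\Omega$, the operator $T_\kappa:=(\partial_x+2\kappa)^{-1}$ has a convolution kernel bounded by $e^{-|\kappa x|/2}$. Splitting $\R$ into intervals of length $R$ and using Young's inequality gives
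\begin{equation}\label{T}
\|T_\kappa f\|_{\tilde p,R}\lesssim|\kappa|^{-1+\frac1p-\frac1{\tilde p}}\|f\|_{p,R}\qtq{for}1\leq p\leq\tilde p\leq\infty.
\end{equation}
As $T_\kappa=T_{\tilde\kappa}+2(\tilde\kappa-\kappa)T_\kappa T_{\tilde\kappa}$, it follows that
\begin{equation}\label{Tcomp}
\|T_\kappa q\|_{2,R}\lesssim\|T_{\tilde\kappa}q\|_{2,R}\qtq{when}|\kappa|\geq|\tilde\kappa|.
\end{equation}
Note that $\|T_1q\|_{2,1}$ is an equivalent norm on $H^{-1}_\uloc$. On bounded subsets of this space, convergence in $H^{-1}_\loc$ amounts to convergence of $T_1q$ in $L^2_\loc$.

Convolving $\langle x\rangle^{-2}$ with a suitable non-negative Schwartz function, we obtain $\omega\approx\langle x\rangle^{-2}$ with $|\omega^{(k)}|\lesssim_k\omega$ and frequency support in $[-\frac1{20},\frac1{20}]$. Put $\omega_N(x)=\omega_{N,y}(x):=\omega(\frac{x-y}{N^2})$. Then
\begin{equation}\label{weights}
\omega_N(x)\lesssim\langle x-x'\rangle^2\omega_N(x')\qtq{and}\omega_{N,y}\lesssim\max\{1,(N/M)^4\}\,\omega_{M,y}.
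\end{equation}
Suppose a symbol $h$ is supported where $|\xi|\lesssim M$ and obeys $|h^{(k)}|\lesssim\mu M^{-k}$ for $0\leq k\leq8$. Then its kernel is $O(\mu M\langle Mx\rangle^{-8})$, and so
\begin{equation}\label{kernel}
\|\omega_Nh(D)f\|_{L^2}+N^2\bigl\|\omega_N^{-1}[h(D),\omega_N^2]f\bigr\|_{L^2}\lesssim\mu\|\omega_Nf\|_{L^2}.
\end{equation}
For the commutator, we used $|\omega_N^2(x)-\omega_N^2(x')|\lesssim N^{-2}\langle x-x'\rangle^5\omega_N(x)\omega_N(x')$.

Large data will be handled by grouping together the frequencies below a threshold $K$. Given $K$, set $\Pi_K:=P_{\leq K}$ and $\Pi_N:=P_N$ for $N>K$, and define
\[
a_N(y):=N^{-1}\|\omega_{N,y}\Pi_Nq\|_{L^2}\qtq{and}[q]_K^2:=\sup_y\sum_{N\geq K}a_N(y)^2.
\]
When $K=1$, we have $\|q\|_{X^s}^2\approx\sup_y\sum N^{2s+2}a_N(y)^2$ and $a_N\lesssim\|P_Nq\|_{2,1}$. This gives the first inclusion in \eqref{embed}, as well as $C^\sigma\subset X^s$ for $\sigma>s+1$ and $B^0_{\infty,2}\subset X^{-1}$. The second inclusion in \eqref{embed} follows from \eqref{weights} and the almost orthogonality of the functions $\omega_1P_Nq$.

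\begin{lemma}\label{L:norms}
Uniformly for $N\geq K\geq1$,
\[
\|T_Nq\|_{2,N^2}\lesssim[q]_K\lesssim\|q\|_{X^{-1}}\lesssim K[q]_K.
\]
\end{lemma}

\begin{proof}
By almost orthogonality and \eqref{kernel},
\[
\|\omega_{N,y}T_Nq\|_{L^2}^2\lesssim\sum_{M\geq K}(M+N)^{-2}\|\omega_{N,y}\Pi_Mq\|_{L^2}^2.
\]
The terms with $M\geq N$ contribute $O([q]_K^2)$ by \eqref{weights}. For $M<N$, we use
\[
\omega_{N,y}(x)^2\lesssim\int\omega_{N,y}(z)^2M^{-2}\omega_{M,z}(x)^2\,dz.
\]
These terms therefore contribute $O\bigl(\int N^{-2}\omega_{N,y}(z)^2\sum_Ma_M(z)^2\,dz\bigr)=O([q]_K^2)$. This proves the first inequality. By \eqref{kernel}, $a_K\lesssim\|T_Kq\|_{2,K^2}$, so the first inequality with threshold $1$ implies the second. The third holds because $\|\omega_MP_Mq\|_{L^2}\lesssim K(a_K+a_{2K})$ for $M\leq K$, by \eqref{weights} and \eqref{kernel}.
\end{proof}

\begin{lemma}\label{L:compact}
Let $Q$ be bounded and equicontinuous in $X^s$.

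\emph{(i)} $Q$ is precompact in $H^{-1}_\loc$, and its closure there is bounded and equicontinuous in $X^s$.

\emph{(ii)} Fix a real Schwartz function $\chi$ with $\chi(0)=1$ and frequency support in $[-\frac1{10},\frac1{10}]$. The Schwartz functions $\chi(x/L)P_{\leq L}q$, with $q\in Q$ and $L\geq1$, form a bounded and equicontinuous subset of $X^s$. Moreover, $\chi(x/L)P_{\leq L}q\lto q$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:norms}, $\|T_1(1-P_{\leq L})q\|_{2,1}\to0$ uniformly on $Q$, while $P_{\leq L}Q$ is bounded in $C^k_b$ for each $k$. Thus (i) follows from the Arzel\`a--Ascoli theorem and Fatou's lemma. For (ii), take $K=1$ and note that by \eqref{kernel}, the quantity $a_N(y)$ for $\chi(x/L)P_{\leq L}q$ is controlled by the $a_M(y)$ for $q$ with $N/4\leq M\leq4N$.
\end{proof}

\section{Weyl functions}\label{S:2}

We shall work with the logarithmic derivatives $m_\kappa=\kappa+v_\kappa$ of the Weyl solutions to $-\psi''+q\psi=-\kappa^2\psi$. They satisfy the Riccati equation
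\begin{equation}\label{Ric}
v_\kappa'+2\kappa v_\kappa+v_\kappa^2=q,\qtq{that is,}m_\kappa'+m_\kappa^2=q+\kappa^2.
\end{equation}
This is the Gardner transform of \cite{MGK}; see \cite{BK,KKL} for its use at low regularity. We define $v_\kappa:=\sum_{\ell\geq1}v_\kappa^{(\ell)}$, where
\begin{equation}\label{series}
v^{(1)}_\kappa=u_\kappa:=T_\kappa q\qtq{and}v^{(\ell)}_\kappa:=-\sum_{k=1}^{\ell-1}T_\kappa\bigl(v_\kappa^{(k)}v_\kappa^{(\ell-k)}\bigr).
\end{equation}
By \eqref{T} and the bound $4^\ell$ on the Catalan numbers,
\begin{equation}\label{vl}
\|v_\kappa^{(\ell)}\|_{2,R}\leq C^\ell|\kappa|^{\frac{1-\ell}2}\|u_\kappa\|_{2,R}^\ell.
\end{equation}

\begin{prop}\label{P:Ric}
There is $\delta>0$ for which the following hold for $\kappa,\tilde\kappa\in\Omega$.

\emph{(i)} Suppose that for some $R\geq1$,
\begin{equation}\label{small}
\|u_\kappa\|_{2,R}\leq\delta|\kappa|^{1/2}.
\end{equation}
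Then the series converges, $\|v_\kappa\|_{2,R}\lesssim\|u_\kappa\|_{2,R}$, and \eqref{Ric} holds. If $q\in C_b^\infty(I\times\R)$ obeys \eqref{small} throughout a time interval $I$, then $v_\kappa\in C^\infty_b(I\times\R)$.

\emph{(ii)} Suppose $\|T_1q\|_{2,1}\leq B$ and $|\kappa|\geq|\tilde\kappa|\gg B^2$. Then
\begin{equation}\label{diff}
\|v_\kappa\|_{2,1}\lesssim B\qtq{and}\|v_\kappa-v_{\tilde\kappa}\|_{L^\infty}\lesssim|\kappa|^{1/2}B.
\end{equation}
If a sequence of such potentials converges in $H^{-1}_\loc$, then $v_\kappa$ converges in $L^2_\loc$ and $v_\kappa-v_{\tilde\kappa}$ converges locally uniformly, to the corresponding functions for the limit.
\end{prop}

\begin{proof}
Convergence follows from \eqref{vl}, and summing \eqref{series} gives $v_\kappa=u_\kappa-T_\kappa(v_\kappa^2)$, which is \eqref{Ric}. As $v_\kappa$ is a power series in $u_\kappa$, it depends smoothly on $t$ in $L^2_\uloc$. The integral equation upgrades this to $L^\infty$, and \eqref{Ric} then controls the $x$ derivatives.

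The bounds \eqref{diff} follow from \eqref{T}, \eqref{Tcomp}, and the identity
\[
v_\kappa-v_{\tilde\kappa}=2(\tilde\kappa-\kappa)T_\kappa u_{\tilde\kappa}-T_\kappa(v_\kappa^2)+T_{\tilde\kappa}(v_{\tilde\kappa}^2).
\]
Finally, $T_\kappa$ maps sequences that are bounded in $L^1_\uloc$ and convergent in $L^1_\loc$ to locally uniformly convergent ones. So each $v^{(\ell)}_\kappa$ converges in $L^2_\loc$, by induction. The last claims follow from \eqref{vl} and the identity above.
\end{proof}

For large $\kappa$, better bounds hold on average in time. Given a compact interval $I\ni0$, let $\|f\|_{*,p}:=\sup_y\|f\|_{L^2_t(I;L^p([y,y+1]))}$. Let $\cQ_B$ be the set of real $q\in C_b^\infty(I\times\R)$ with
\[
\sup_{t\in I}\|T_1q(t)\|_{2,1}\leq B\qtq{and}\|q\|_{*,2}\leq B.
\]

\begin{lemma}\label{L:st}
For $q\in\cQ_B$ and $\kappa\in\Omega$ with $|\kappa|\gg B^2$,
\[
|\kappa|\,\|v_\kappa\|_{*,2}+|\kappa|^{1/2}\|v_\kappa\|_{*,\infty}+|\kappa|^{3/2}\sup_y\int_I\!\int_y^{y+1}|v_\kappa|^3\,dx\,dt\lesssim_B1.
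\]
\end{lemma}

\begin{proof}
The proof of \eqref{T} applies equally to the norms $\|\cdot\|_{*,p}$. As $\|v_\kappa^2\|_{*,1}\lesssim B\|v_\kappa\|_{*,2}$, the integral equation gives
\[
\|v_\kappa\|_{*,2}\lesssim|\kappa|^{-1}B+|\kappa|^{-1/2}B\|v_\kappa\|_{*,2}\qtq{and}\|v_\kappa\|_{*,\infty}\lesssim|\kappa|^{-1/2}B+B\|v_\kappa\|_{*,2}.
\]
This proves the first two bounds. The third follows from these, \eqref{diff}, and H\"older's inequality.
\end{proof}

\section{Dynamics}\label{S:3}

Let us write $v^\pm_\kappa:=v_\kappa\pm v_{-\kappa}$ and define
\begin{gather}
V_\kappa:=(2q-4\kappa^2)m_\kappa-q'=-4\kappa^3-v_\kappa''+6\kappa v_\kappa^2+2v_\kappa^3,\label{V}\\
\rho_\kappa:=q-\kappa v_\kappa^-\qtq{and}j_\kappa:=(2q-4\kappa^2)\rho_\kappa.\notag
\end{gather}
The two expressions for $V_\kappa$ agree by \eqref{Ric}. The diagonal Green's function is $(m_\kappa-m_{-\kappa})^{-1}$, so $\rho_\kappa$ differs from $2\kappa$ times the density of \cite{KV} only by a derivative that is linear in $q$.

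\begin{prop}\label{P:dyn}
Let $q,f\in C_b^\infty(I\times\R)$ satisfy
\begin{equation}\label{forced}
\partial_tq=-q'''+6qq'+f',
\end{equation}
and suppose that \eqref{small} holds for $\pm\kappa$ at all times in $I$. Then $G_\kappa:=\partial_tv_\kappa-V_\kappa'$ obeys $G_\kappa'+2m_\kappa G_\kappa=f'$. If $f\equiv0$, then
\begin{equation}\label{law}
\partial_tv_\kappa=V_\kappa'\qtq{and}\partial_t\rho_\kappa=(q^2-q''+j_\kappa)'.
\end{equation}
\end{prop}

\begin{proof}
The first claim is Miura's identity \cite{Miura}: by \eqref{Ric},
\[
\partial_tq+q'''-6qq'=(\partial_x+2m_\kappa)\bigl(\partial_tv_\kappa+v_\kappa'''-6(2\kappa v_\kappa+v_\kappa^2)v_\kappa'\bigr).
\]
If $f\equiv0$, then $G_\kappa=-2T_\kappa(v_\kappa G_\kappa)$, and so $G_\kappa=0$ by \eqref{T} and \eqref{small}. Since $\kappa(m_\kappa-m_{-\kappa})=q+2\kappa^2-\rho_\kappa$, we then have
\[
\partial_t\rho_\kappa=\bigl[-q''+3q^2-(2q-4\kappa^2)(q+2\kappa^2-\rho_\kappa)\bigr]',
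\]
which simplifies to \eqref{law}.
\end{proof}

We now localize this conservation law in frequency. For the rest of this section, $q$ is a real Schwartz function. Fix a threshold $K$ and an even integer $J\geq6$, on which implicit constants may depend. For $N\geq K$, put $\nu=0$ if $N=K$ and $\nu=J$ if $N>K$. Let
\begin{equation}\label{filter}
c(S)=\sum_{i=0}^{\nu+J+1}c_iS^i:=\text{const}\cdot\prod_{p=-\nu}^J(S-4^p)\qtq{and}\cC_NF:=\sum_ic_iF(2^iN)
\end{equation}
for any function $F$ of $\kappa$. Thus $\cC_N$ annihilates $\kappa^{2p}$ for $-\nu\leq p\leq J$.

Expanding in powers of $\kappa$, we see that the nonzero rational function $\cC_N(\xi^2+4\kappa^2)^{-1}$ is $O(\xi^{2\nu})$ at zero and $O(\xi^{-2J-4})$ at infinity. This determines its numerator up to a constant factor. We may therefore normalize $c$ so that
\begin{equation}\label{beta}
\cC_N\frac1{\xi^2+4\kappa^2}=N^{-2}\beta(\xi/N)^2,\qtq{where}\beta(\xi):=\xi^\nu\prod_{i=0}^{\nu+J+1}(\xi^2+4^{i+1})^{-1/2}.
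\end{equation}

We call a real function $\phi$ \emph{admissible} (at scale $N$, centered at $y$) if its frequency support lies in $[-\frac1{10},\frac1{10}]$ and
\[
|\phi|+|\phi'|\lesssim\omega_{N,y}^2\qtq{and}\|\phi''/\omega_{N,y}\|_{L^2}\lesssim1.
\]
Both $\omega_N^2$ and $N^2(\omega_N^2)'$ are admissible. With $r_\kappa:=(4\kappa^2-\partial_x^2)^{-1}q=-T_{-\kappa}u_\kappa$, define
\[
\cR_\kappa:=\int\phi\,(\rho_\kappa-qr_\kappa)\,dx\qtq{and}\tilde\cR_\kappa:=\frac2{N^2}\int\phi\,q\,(\rho_\kappa+r_\kappa'')\,dx-\frac{4\kappa^2}{N^2}\cR_\kappa.
\]
Observe that $j_\kappa=-3qr_\kappa''-q^2+2q(\rho_\kappa+r_\kappa'')-4\kappa^2(\rho_\kappa-qr_\kappa)$ and that $\cC_N$ annihilates constants. Writing $\beta_N=\beta(D/N)$, we deduce from \eqref{beta} that
\begin{equation}\label{split}
\begin{aligned}
\int\phi\,\cC_N\rho\,dx&=N^{-2}\int\phi\,q\,\beta_N^2q\,dx+\cC_N\cR,\\
N^{-2}\int\phi\,\cC_Nj\,dx&=3N^{-2}\int\phi\,q\,(D/N)^2\beta_N^2q\,dx+\cC_N\tilde\cR.
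\end{aligned}
\end{equation}
The main terms will be estimated through
\[
\cE_N(y):=\sum_{M\geq K}\min\bigl\{\tfrac MN,\tfrac NM\bigr\}^{J-3}a_M(y)^2.
\]

\begin{lemma}\label{L:quad}
For admissible $\phi$, the first term on the right of each line of \eqref{split} is $O(\cE_N)$. Moreover, there is $c_*>0$ such that
\[
N^{-2}\int\omega_N^2\,q\,\beta_N^2q\,dx\geq c_*a_N^2-O(N^{-2}\cE_N).
\]
\end{lemma}

\begin{proof}
Write $q=\sum_{M\geq K}\Pi_Mq$ and $\theta=M/N$. After a smooth cutoff to a neighborhood of the support of $\Pi_M$, the symbol of $\beta_N$ satisfies the hypotheses of \eqref{kernel} with $\mu=\min\{\theta^J,\theta^{-J-2}\}$. (When $\nu=0$, only $\theta\geq1$ occurs.) The symbols of $\beta_N^2$ and $(D/N)^2\beta_N^2$ satisfy them with $\mu=\min\{\theta^{2J},\theta^{-2J-2}\}$. Also, by \eqref{weights},
\[
N^{-1}\|\omega_N\Pi_Mq\|_{L^2}\lesssim\max\{\theta,\theta^{-3}\}\,a_M.
\]
In view of the frequency support of $\phi$, only comparable frequencies interact in the main terms. They are therefore $O(\sum_M\min\{\theta^{2J-6},\theta^{-2J}\}a_M^2)=O(\cE_N)$.

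Next, we write
\[
\int\omega_N^2\,q\,\beta_N^2q\,dx=\|\omega_N\beta_Nq\|_{L^2}^2+\int\beta_Nq\cdot[\beta_N,\omega_N^2]q\,dx.
\]
As $\beta(\xi/N)$ does not vanish on the support of $\Pi_N$, \eqref{kernel} shows that the first term is $\gtrsim N^2a_N^2$. Applying \eqref{kernel} to each $\Pi_Mq$, we find that the second is
\[
O\Bigl(\Bigl[\sum_M\min\{\theta^{J-3},\theta^{-J-1}\}a_M\Bigr]^2\Bigr)=O(\cE_N).\qedhere
\]
\end{proof}

\begin{lemma}\label{L:rem}
Let $\phi$ be admissible and write $\tn q:=\|T_Nq\|_{2,N^2}$. There is $\delta_J>0$ such that if $\tn q\leq\delta_JN^{1/2}$, then
\begin{equation}\label{rem1}
|\cC_N\cR|+|\cC_N\tilde\cR|\lesssim N^{-1/2}(1+\tn q)^3.
\end{equation}
Moreover, let $\sigma\geq-1$ and let $J$ be large enough, depending only on $\sigma$. If $\|q\|_{X^\sigma}\leq B$ and $N>K$ is large enough, depending on $B$ and $J$, then
\begin{equation}\label{rem2}
|\cC_N\cR|+|\cC_N\tilde\cR|\lesssim_{B}N^{-2\sigma-2-\frac14}.
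\end{equation}
\end{lemma}

\begin{proof}
A superscript $(\ell)$ will denote the part homogeneous of degree $\ell$ in $q$. We first show that for real $\kappa\approx N$ with $\kappa\geq N$, and with no smallness assumption,
\begin{equation}\label{hom}
|\cR_\kappa^{(\ell)}|+|\tilde\cR_\kappa^{(\ell)}|\leq C^\ell N^{-\frac12\max\{1,\ell-2\}}\tn q^\ell.
\end{equation}
Summing this in $\ell$ yields \eqref{rem1}. By homogeneity, we may assume $\tn q=1$. We abbreviate $\|\cdot\|_p=\|\cdot\|_{p,N^2}$ and note that $\|u_{\pm\kappa}\|_2\lesssim1$ by \eqref{Tcomp}.

We have $u_{\pm\kappa}=\pm2\kappa r_\kappa-r_\kappa'$ and $\pm2\kappa T_{\pm\kappa}=1-\partial_xT_{\pm\kappa}$. Hence
\[
\rho_\kappa^{(1)}=-r_\kappa''\qtq{and}\rho_\kappa^{(2)}=qr_\kappa+\bigl[r_\kappa r_\kappa'-\tfrac12T_\kappa(u_\kappa^2)-\tfrac12T_{-\kappa}(u_{-\kappa}^2)\bigr]'.
\]
As $N\|r_\kappa\|_2+\|r_\kappa'\|_2\lesssim1$, integration by parts and \eqref{T} show that $\cR_\kappa^{(1)}$ and $\cR_\kappa^{(2)}$ are $O(N^{-1})$. For $\ell\geq2$, \eqref{T}, \eqref{series}, and \eqref{vl} give
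\[
N\|v_{\pm\kappa}^{(\ell)}\|_1+\|v_{\pm\kappa}^{(\ell)}\|_\infty\leq C^\ell N^{1-\frac\ell2}.
\]
The first of these bounds completes the proof of \eqref{hom} for $\cR_\kappa$.

For $\tilde\cR_\kappa$, it remains to estimate, for $\ell\geq2$, the following term of degree $\ell+1$:
\begin{equation}\label{qrho}
N^{-2}\int\phi\,q\,\rho_\kappa^{(\ell)}dx=-\kappa N^{-2}\int u_N\,(2N-\partial_x)\bigl[\phi\,(v_\kappa^-)^{(\ell)}\bigr]dx.
\end{equation}
We have $\|(v_\kappa^-)^{(k)}\|_\infty\leq C^kN^{1-k/2}$ for all $k\geq1$; when $k=1$, this follows from $(v_\kappa^-)^{(1)}=4\kappa r_\kappa$ and \eqref{T}. Subtracting the Riccati equations for $\pm\kappa$ gives
\begin{equation}\label{vminus}
(v_\kappa^-)'=-(2\kappa+v_\kappa^-)v_\kappa^+,
\end{equation}
an identity that holds degree by degree. Thus $\|\partial_x(v_\kappa^-)^{(\ell)}\|_2\leq C^\ell N^{1+(1-\ell)/2}$. Together with \eqref{vl}, this bounds \eqref{qrho} by $C^\ell N^{(1-\ell)/2}$ and so proves \eqref{hom}.

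We turn to \eqref{rem2}. By Lemma~\ref{L:norms}, $\tn q\lesssim B$. Fix an integer $\ell_0\geq4\sigma+7$. By \eqref{hom}, the terms with $\ell>\ell_0$ contribute $O_B(N^{-2\sigma-3})$. For $\ell\leq\ell_0$, polarization extends \eqref{hom} to the associated symmetric $\ell$-linear forms. Let $\eta=(8\sigma+16)^{-1}$ and $\Lambda\approx N^{1-\eta}$, and split each argument as
\[
q=q_{\rm lo}+q_{\rm hi}\qtq{with}q_{\rm lo}=P_{\leq\Lambda}q.
\]
By Lemma~\ref{L:norms}, $\tn{q_{\rm hi}}\lesssim\Lambda^{-\sigma-1}B$. The terms containing at least two copies of $q_{\rm hi}$ are therefore $O_B(N^{-1/2}\Lambda^{-2\sigma-2})$, which is acceptable.

Our forms are built from products, Fourier multipliers, and integration against $\phi$. So in a term containing exactly one copy of $q_{\rm hi}$, we may replace it by $P_{\leq\Lambda_1}q_{\rm hi}$, where $\Lambda_1$ is the least dyadic number with $\Lambda_1\geq2\ell_0\Lambda$. Polarizing again, it remains to bound $\cC_N\cR^{(\ell)}$ and $\cC_N\tilde\cR^{(\ell)}$ at a potential that has frequency support in $[-2\Lambda_1,2\Lambda_1]$ and, by Bernstein's inequality, is $O_B(N^{3/2})$ in $L^\infty$.

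All products that then arise have frequency support in $[-\lambda,\lambda]$, where $\lambda=2\ell_0\Lambda_1\approx\Lambda$. On bounded functions of this kind, $\partial_x$ has norm at most $\lambda$. Hence
\[
T_\kappa=\sum_{k\geq0}(-\partial_x)^k(2\kappa)^{-k-1}
\]
for both signs of $\kappa$, and this series converges for all complex $|\kappa|>\lambda/2$. Thus $\cR_\kappa^{(\ell)}$ and $\tilde\cR^{(\ell)}_\kappa$ extend holomorphically to this region. They are even in $\kappa$, as $\rho_\kappa$ and $r_\kappa$ are. They are $O(|\kappa|^2)$ at infinity and $O_B(N^{C_\sigma})$ on the circle $|\kappa|=\lambda$, with $C_\sigma$ independent of $J$. Since $\cC_N$ annihilates $\kappa^{2p}$ for $|p|\leq J$, Cauchy's estimates for the Laurent coefficients give the bound $O_B(N^{C_\sigma}(\lambda/N)^{2J})=O_B(N^{C_\sigma-2J\eta})$. This is acceptable for $J$ large.
\end{proof}

\section{Boundedness and equicontinuity}\label{S:4}

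\begin{prop}\label{P:apriori}
Fix $s\geq-1$ and $T>0$. Let $Q$ be a set of Schwartz functions that is bounded in $X^s$, and let $Q^*$ consist of the values at times $|t|\leq T$ of the solutions with data in $Q$. Then $Q^*$ is bounded in $X^s$. If $Q$ is equicontinuous in $X^s$, then so is $Q^*$. Moreover, \eqref{growth} holds for Schwartz solutions.
\end{prop}

\begin{proof}
By iteration and the symmetry $q(t,x)\mapsto q(-t,-x)$, it suffices for the first two claims to consider $0\leq t\leq1$.

\emph{Step 1: The basic inequality.} Suppose that for all $N\geq K$ and $0\leq t\leq t_*\leq1$,
\begin{equation}\label{boot}
\|T_Nq(t)\|_{2,N^2}\leq\delta_JN^{1/2}.
\end{equation}
Let $\eps_N$ be the supremum of $|\cC_N\cR|+|\cC_N\tilde\cR|$ over these times, all centers $y$, and all admissible $\phi$. By \eqref{law}, $\partial_t\cC_N\rho=(\cC_Nj)'$. We integrate this against $\omega_{N,y}^2$ and apply \eqref{split} and Lemma~\ref{L:quad} to obtain
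\[
a_N(t,y)^2\lesssim\cE_N(0,y)+N^{-2}\cE_N(t,y)+\int_0^t\cE_N(t',y)\,dt'+\eps_N.
\]
Let $\lambda_N>0$ satisfy $\lambda_N\leq\lambda_{2N}\leq2^{J-4}\lambda_N$, so that $\sum\lambda_N\cE_N\lesssim\sum\lambda_Na_N^2$. These sums are finite, as $q$ is Schwartz. Multiply by $\lambda_N$ and sum. If $K$ is large, depending only on $J$, the second term on the right can be absorbed. Gronwall's inequality then yields
\begin{equation}\label{basic}
\sum_{N\geq K}\lambda_Na_N(t,y)^2\lesssim\sum_{N\geq K}\lambda_Na_N(0,y)^2+\sum_{N\geq K}\lambda_N\eps_N\qtq{for}0\leq t\leq t_*.
\end{equation}

\emph{Step 2: Boundedness in $X^{-1}$.} Take $J=6$, $\lambda_N\equiv1$, and $A=1+\|q(0)\|_{X^{-1}}$. By Lemma~\ref{L:norms}, $[q(0)]_K\lesssim A$. Suppose $[q(t)]_K\leq2C_1A$ on $[0,t_*]$, and take $K\approx C_2A^2$ with $C_2$ large depending on $C_1$. Then Lemma~\ref{L:norms} gives \eqref{boot}, and \eqref{rem1} gives
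\[
\sum_{N\geq K}\eps_N\leq CK^{-1/2}(C_1A)^3\leq A^2.
\]
Thus \eqref{basic} shows that $[q(t)]_K\leq C_1A$ on $[0,t_*]$, provided $C_1$ is a large absolute constant. As $t\mapsto[q(t)]_K$ is continuous, we conclude that
\begin{equation}\label{unit}
[q(t)]_K\lesssim A\qtq{and}\|q(t)\|_{X^{-1}}\lesssim KA\approx A^3\qtq{for}|t|\leq1.
\end{equation}

\emph{Step 3: Higher regularity and equicontinuity.} Let $\sigma=\max\{-1,s-\frac1{10}\}$. By Step 2 and induction, we may assume that $Q^*$ is bounded in $X^\sigma$. Choose $J\geq2s+7$ large enough for \eqref{rem2}. Then choose $K$ so large that Step 1 applies on $[0,1]$ to all solutions with data in $Q$. By Lemma~\ref{L:rem}, $\eps_N\lesssim_QN^{-2s-2-\frac1{20}}$; for the finitely many $N$ not covered by \eqref{rem2}, we use \eqref{rem1}. Apply \eqref{basic} with
\[
\lambda_N=N^{2s+2}\min\{1,N/L\}.
\]
The choice $L=1$, together with \eqref{unit} for the frequencies $N\leq K$, shows that $Q^*$ is bounded in $X^s$. If $Q$ is equicontinuous, the right side of \eqref{basic} tends to zero as $L\to\infty$, uniformly in $y$ and in the data. Hence $Q^*$ is equicontinuous.

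\emph{Step 4: Long times.} The function $\tilde q(t,x)=K^2q(K^3t,Kx)$ also solves \eqref{KdV}. Changing variables in the definition of $[\,\cdot\,]_K$ shows that
\[
\|q(K^3t)\|_{X^{-1}}\lesssim[\tilde q(t)]_K\lesssim K^7\|q(K^3t)\|_{X^{-1}}.
\]
Thus \eqref{growth} follows from Lemma~\ref{L:norms} and the second bound in \eqref{unit}, applied to $\tilde q$ with the dilation factor $K\approx\langle t\rangle^{1/3}$.
\end{proof}

\section{Local smoothing}\label{S:5}

For data in $H^{-1}(\R)$, the following estimate is due to Buckmaster and Koch \cite{BK}; see also \cite{KV}. Those proofs use a monotone weight, which is not available without decay. Instead, we move the flux at frequency $N$ out to distance $N^2$, one frequency at a time.

\begin{prop}\label{P:ls}
For every Schwartz solution and every $T>0$,
\[
\sup_y\int_{-T}^T\int_y^{y+1}q(t,x)^2\,dx\,dt\leq C\bigl(T,\|q(0)\|_{X^{-1}}\bigr).
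\]
\end{prop}

\begin{proof}
By Proposition~\ref{P:apriori} and symmetry, it suffices to treat $y=0$ and $0\leq t\leq1$. Take $J$, $A$, and $K$ as in Step 2 above. Fix a Schwartz function $h\geq0$ with $\int h=1$, which is positive on $[0,1]$ and has frequency support in $[-\frac1{10},\frac1{10}]$. For $N>K$, both $h(x/N^2)$ and
\[
\vartheta_N(x):=\int_{-\infty}^x\bigl[h(x')-N^{-2}h(x'/N^2)\bigr]dx'
\]
are admissible at scale $N$. By \eqref{law},
\[
\int_0^1\!\!\int h\,\cC_Nj\,dx\,dt=\int_0^1N^{-2}\!\int h(x/N^2)\,\cC_Nj\,dx\,dt-\Bigl[\int\vartheta_N\,\cC_N\rho\,dx\Bigr]_{t=0}^{t=1}.
\]
Using \eqref{split}, Lemma~\ref{L:quad}, \eqref{rem1}, and \eqref{unit}, we deduce that
\begin{equation}\label{ls1}
\sum_{N>K}\Bigl|\int_0^1\!\!\int h\,\cC_Nj\,dx\,dt\Bigr|\lesssim A^2.
\end{equation}

Without the absolute values, this sum telescopes. Indeed, by \eqref{filter}, $c(S)=(1-S)\tilde c(S)$ with $\tilde c(1)\neq0$. Defining $\tilde\cC_N$ from $\tilde c$, we have $\cC_N=\tilde\cC_N-\tilde\cC_{2N}$. To find the limit as $N\to\infty$, note that $\|T_\kappa\|_{L^\infty\to L^\infty}\leq|2\kappa|^{-1}$ for real $\kappa$. So for our fixed Schwartz solution, \eqref{series} gives
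\[
v_\kappa=\frac q{2\kappa}-\frac{q'}{4\kappa^2}+\frac{q''-q^2}{8\kappa^3}+O(\kappa^{-4})\qtq{as}\kappa\to\pm\infty,
\]
uniformly in $x$ and $t$. Hence $j_\kappa\to q''-q^2$. Since $j_\kappa=2q^2-2\kappa qv_\kappa^--4\kappa^2\rho_\kappa$, we obtain
\[
\sum_{N>K}\cC_Nj=\tilde c(1)(3q^2-q'')-\tilde\cC_{2K}\bigl[2\kappa qv^-_\kappa+4\kappa^2\rho_\kappa\bigr].
\]
By \eqref{unit}, $q(t)$ is bounded in $H^{-1}_\uloc$ in terms of $A$. For $\kappa\approx K$, the functions $v_{\pm\kappa}$ are likewise bounded in $L^2_\uloc$, and $v_\kappa^-$ is bounded in $H^1_\uloc$, by \eqref{diff} and \eqref{vminus}. (These bounds apply because $\|T_Kq\|_{2,1}\lesssim A$, and the proof of \eqref{diff} works with $T_K$ in place of $T_1$.) So every term on the right other than $3\tilde c(1)q^2$ integrates against $h$ to $O_A(1)$. The claim now follows from \eqref{ls1}.
\end{proof}

\section{Well-posedness}\label{S:6}

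Fix a compact interval $I\ni0$. We call a sequence $q_n\in\cQ_B$ an \emph{approximate solution} if each $q_n$ solves \eqref{forced} with some $f_n\in C_b^\infty(I\times\R)$, and either all $f_n$ vanish, or
\begin{equation}\label{approx}
\sup_{n,t}\bigl(\|q_n(t)\|_{2,1}+\|f_n(t)\|_{1,1}\bigr)<\infty\qtq{and}f_n\to0\text{ in }L^1_\loc(I\times\R).
\end{equation}
The second alternative is needed only for Theorem~\ref{T:unique}.

\begin{theorem}\label{T:stab}
Let $q_n$ and $\tilde q_n$ be approximate solutions whose initial data have the same limit in $H^{-1}_\loc$. If $t_n\in I$, and if $q_n(t_n)$ and $\tilde q_n(t_n)$ both converge in $H^{-1}_\loc$, then their limits agree.
\end{theorem}

\begin{proof}
Fix $K\gg B^2$ and let $\Gamma:=\{\kappa:|\kappa|\geq K,\ |\arg\kappa|\leq\frac{2\pi}5\}$, so that $\pm\Gamma\subset\Omega$. We suppress the index $n$, and tildes indicate objects built from $\tilde q_n$. The point $(t,x)$ is confined to a compact set. Implicit constants are independent of $n$ and $\kappa$, while $o(1)$ refers to $n\to\infty$ with $\kappa$ fixed.

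\emph{Step 1: Weyl solutions.} Fix $\chi\in C_c^\infty((0,1))$ with $\int\chi=1$. For $\kappa\in\pm\Gamma$, define $\Sigma_\kappa(t,x)$ by
\[
\Sigma_\kappa'=v_\kappa,\qquad\Sigma_\kappa(0,0)=0,\qquad\frac d{dt}\int\chi\Sigma_\kappa\,dx=\int\chi\,(V_\kappa+4\kappa^3)\,dx.
\]
By \eqref{diff}, \eqref{V}, and Lemma~\ref{L:st},
\begin{equation}\label{phase}
|\Sigma_\kappa(t,x)|\lesssim1\qtq{uniformly for}\kappa\in\pm\Gamma.
\end{equation}
Let $\psi_\kappa:=\exp(\kappa x-4\kappa^3t+\Sigma_\kappa)$. Then
\[
\psi_\kappa'=m_\kappa\psi_\kappa\qtq{and}\partial_t\psi_\kappa=(V_\kappa+E_\kappa)\psi_\kappa,
\]
where $E_\kappa'=G_\kappa$ and $\int\chi E_\kappa\,dx=0$.

Put $H_\kappa:=G_\kappa-f$. We claim that $E_\kappa$ and $H_\kappa$ are $o(1)$ in $L^1_tL^\infty_{x,\loc}$. If $f\equiv0$, they vanish by Proposition~\ref{P:dyn}. Under \eqref{approx}, the integral equation for $v_\kappa$ and \eqref{T} give $\|v_\kappa\|_{L^\infty}\lesssim1$. So $|\Re m_\kappa|\geq1$, with a fixed sign, once $K$ is large. As $H_\kappa$ is bounded and $H_\kappa'+2m_\kappa H_\kappa=-2m_\kappa f$, we get $|H_\kappa|\lesssim|\kappa|\,e^{-|\cdot|}*|f|$. The claim follows from \eqref{approx}.

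\emph{Step 2: The transfer matrix.} Write $z=\kappa^2$, $\zeta=z-K^2$, $m=m_K$, and $d=m_\kappa-m$. From \eqref{Ric} and \eqref{V}, we find that $d'=\zeta-d(d+2m)$ and
\begin{align*}
V_\kappa-V_K&=(2q-4z)d-4\zeta m,\\
d\,(V_\kappa+V_K)+(V_\kappa-V_K)'&=4\zeta md-\zeta(2q+4K^2+4z-4m^2).
\end{align*}
Consequently, the vector $Z=(Z_1,Z_2):=(\psi_\kappa/\psi_K,\ \psi_\kappa\psi_Kd)$ satisfies $Z'=\mathsf AZ$ and $\partial_tZ=\mathsf BZ+\mathsf e$, where
\[
\mathsf A=\begin{pmatrix}0&\psi_K^{-2}\\ \zeta\psi_K^2&0\end{pmatrix},\qquad
\mathsf B=\begin{pmatrix}-4\zeta m&(2q-4z)\psi_K^{-2}\\ -\zeta(2q+4K^2+4z-4m^2)\psi_K^2&4\zeta m\end{pmatrix},
\]
and $\mathsf e=\bigl((E_\kappa-E_K)Z_1,\ (E_\kappa+E_K)Z_2+\psi_\kappa\psi_K(H_\kappa-H_K)\bigr)$. By \eqref{diff} and Step 1, $\mathsf e=o(1)$ in $L^1_tL^\infty_{x,\loc}$.

The matrices $\mathsf A$ and $\mathsf B$ are polynomials in $z$, and so make sense for all $z\in\C$. Since $q\in\cQ_B$, we can choose $x_*\in[0,1]$, depending on $n$, so that $\int_I(|q|+m^2)(t,x_*)\,dt\lesssim1$. Let $Y(t,x;z)$ be the propagator of the system $Z'=\mathsf AZ$, $\partial_tZ=\mathsf BZ$ along the polygonal path
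\[
(0,0)\to(0,x_*)\to(t,x_*)\to(t,x).
\]
It is entire in $z$. By \eqref{phase} and Gronwall's inequality,
\begin{equation}\label{order}
\|Y(t,x;z)\|\leq\exp\bigl(C(1+|z|^2)\bigr).
\end{equation}
For $\kappa\in\Gamma$, put $\mu_\pm:=(m_{\pm\kappa}-m_K)(0,0)$. Duhamel's formula gives
\begin{equation}\label{row}
Y_{11}(t,x;\kappa^2)+\mu_\pm Y_{12}(t,x;\kappa^2)=(\psi_{\pm\kappa}/\psi_K)(t,x)+o(1).
\end{equation}
By Proposition~\ref{P:Ric}(ii), we have $|\mu_+-\mu_-|\geq|\kappa|$. The same proposition shows that $\mu_\pm$ and $\tilde\mu_\pm$ converge to the same limits, because the initial data do.

\emph{Step 3: An entire function.} Fix $x$ and consider
\[
F_n(z):=\bigl(Y_{11}\tilde Y_{12}-Y_{12}\tilde Y_{11}\bigr)(t_n,x;z).
\]
By \eqref{order}, these form a normal family, and any subsequential limit $F$ has order at most two. For $\kappa\in\Gamma$, \eqref{row} yields
\[
(\mu_--\mu_+)F_n(\kappa^2)=\frac{\psi_\kappa\tilde\psi_{-\kappa}-\psi_{-\kappa}\tilde\psi_\kappa}{\psi_K\tilde\psi_K}(t_n,x)+o(1).
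\]
The factors $e^{\pm(\kappa x-4\kappa^3t_n)}$ cancel in the numerator. So \eqref{phase} shows that
\[
|F(z)|\lesssim|z|^{-1/2}\qtq{when}|z|\geq K^2\text{ and }|\arg z|\leq\tfrac{4\pi}5.
\]
The remaining sector has opening $\frac{2\pi}5<\frac\pi2$, so $F$ is bounded there too, by the Phragm\'en--Lindel\"of principle. By Liouville's theorem, $F\equiv0$. Thus $F_n(z)\to0$ for all $z$.

\emph{Step 4: Conclusion.} At $z=K^2$, both $\mathsf A$ and $\mathsf B$ are strictly upper triangular. Hence $Y_{11}=Y_{22}=1$ and $Y_{12}'=\psi_K^{-2}$. Applying Step 3 at two points $x_1,x_2$, we deduce that
\[
\int_{x_1}^{x_2}\bigl(\psi_K^{-2}-\tilde\psi_K^{-2}\bigr)(t_n,x)\,dx\to0.
\]
The real functions $\log\psi_K(t_n)$ and $\log\tilde\psi_K(t_n)$ are bounded in $H^1_\loc$. By the Arzel\`a--Ascoli theorem, their difference must therefore tend to zero locally uniformly. Differentiating gives $v_K(t_n)-\tilde v_K(t_n)\to0$ as distributions. By Proposition~\ref{P:Ric}(ii), the two limiting potentials have the same $v_K$, and so they coincide by \eqref{Ric}.
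\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Given $q\in X^{-1}$, Lemma~\ref{L:compact}(ii) provides Schwartz solutions $q_n$ with $q_n(0)\lto q$. Consider any such sequence and any compact interval $I\ni0$. By Propositions~\ref{P:apriori} and~\ref{P:ls}, $q_n$ is an approximate solution, and $\{q_n(t):n\geq1,\ t\in I\}$ is bounded and equicontinuous in $X^{-1}$. This set is precompact in $H^{-1}_\loc$. If $q_n$ were not Cauchy in $C(I;H^{-1}_\loc)$, we could therefore find two subsequences and times $t_n$ contradicting Theorem~\ref{T:stab}.

We define $\Phi(t,q):=\lim q_n(t)$. Interlacing two sequences shows that the limit depends only on $q$, and no other definition is compatible with the continuity required. The group property and translation invariance are inherited from Schwartz solutions. By Lemma~\ref{L:compact}, so are \eqref{growth} and the other conclusions of Proposition~\ref{P:apriori} for bounded equicontinuous subsets of $X^s$. In particular, $\Phi(t)$ preserves $X^s$.

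Now suppose $q_n\lto q$ in $X^{-1}$. Choose $L_n$ so that the Schwartz solution with data $\chi(x/L_n)P_{\leq L_n}q_n$ is within $1/n$ of $\Phi(\cdot,q_n)$, in a metric for $C(I;H^{-1}_\loc)$. These data converge to $q$ in the sense $\lto$. Hence $\Phi(\cdot,q_n)\to\Phi(\cdot,q)$ in $C(I;H^{-1}_\loc)$, which proves the first continuity statement.

Next, suppose $q_n\to q$ in $X^s$ and $t_n\to t$. The set $\{\Phi(t_n,q_n)\}$ is equicontinuous in $X^s$. So to prove convergence in norm, it suffices to show that
\[
\bigl\|P_N[\Phi(t_n,q_n)-\Phi(t,q)]\bigr\|_{L^\infty}\to0\qtq{for each}N.
\]
If this fails, then along a subsequence there are points $y_n$ at which this function stays away from zero. Passing to a further subsequence, $q(\cdot+y_n)\lto q_\infty$ for some $q_\infty\in X^{-1}$, and so also $q_n(\cdot+y_n)\lto q_\infty$. Then $\Phi(t_n,q_n)(\cdot+y_n)$ and $\Phi(t,q)(\cdot+y_n)$ both converge to $\Phi(t,q_\infty)$ in the sense $\lto$. Applying $P_N$ and evaluating at the origin gives a contradiction.

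It remains to show that $q(t):=\Phi(t,q)$ is a distributional solution. Let $q_n$ be Schwartz solutions as at the start of the proof. By weak lower semicontinuity, $\|q\|_{*,2}<\infty$. For large real $\kappa$, Proposition~\ref{P:Ric}(ii) shows that $v_\kappa(q_n(t))\to v_\kappa(q(t))$ boundedly in $L^2_\loc$ for each $t$. Thus the bounds of Lemma~\ref{L:st} hold for $v_\kappa=v_\kappa(q)$, and by H\"older's inequality the convergence also holds in $L^3_\loc(I\times\R)$. Passing to the limit in \eqref{law}, we obtain
\[
\partial_t(2\kappa v_\kappa)=-(2\kappa v_\kappa)'''+\bigl[3(2\kappa v_\kappa)^2+4\kappa v_\kappa^3\bigr]'
\]
as distributions. Now send $\kappa\to\infty$. By Lemma~\ref{L:st}, $\kappa v_\kappa^3\to0$ in $L^1_\loc$ and
\[
\|2\kappa v_\kappa-2\kappa T_\kappa q\|_{*,2}=\|2\kappa T_\kappa(v_\kappa^2)\|_{*,2}\lesssim\kappa^{1/2}\|v_\kappa\|_{*,2}\to0.
\]
As $2\kappa T_\kappa$ is an approximate identity, $2\kappa v_\kappa\to q$ in $L^2_\loc(I\times\R)$. This yields \eqref{KdV}.
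\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:bounded}]
We have $q\in X^s$ for $-1\leq s<\sigma-1$, and $X^s\subset H^s_\uloc\subset C_b$ when $s>\frac12$. So only almost periodicity needs comment. Fix $\frac12<s<\sigma-1$. The translates of $q$ are bounded and equicontinuous in $X^s$, so any uniformly convergent sequence of them converges in $X^s$. The corresponding translates of $\Phi(t,q)$ then converge uniformly, and Bochner's criterion applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:unique}]
Let $I\ni0$ be a compact subinterval of the interval of existence. Let $q_n=\eta_n*q$, where $\eta_n$ is a compactly supported spacetime mollifier. Then $q_n$ solves \eqref{forced} on $I$ with $f_n=3(\eta_n*q^2-q_n^2)$, and \eqref{approx} holds. For each $t\in I$, we have $q_n(t)\to q(t)$ weakly in $L^2_\loc$, and hence strongly in $H^{-1}_\loc$. Both claims follow from Theorem~\ref{T:stab}. For the first, let $\tilde q_n$ be the mollifications of another solution. For the second, let $\tilde q_n$ be Schwartz solutions with $\tilde q_n(0)\lto q(0)$.
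\end{proof}

\section{Ill-posedness}\label{S:7}

By Miura's identity, $q=w'+w^2$ solves \eqref{KdV} whenever $w$ solves
\begin{equation}\label{mKdV}
\partial_tw=-w'''+2(w^3)'.
\end{equation}
This equation conserves $\int w^2$ and $\int(w')^2+w^4$.

Fix a real Schwartz function $f$ with $\|f\|_{L^2}=1$ and frequency support in $\{1\leq|\xi|\leq2\}$. Let $F_N$ solve $\partial_tF_N=-F_N'''$ with $F_N(1,x)=N^{1/2}f(Nx)$. Write $\tau=1-t\in[0,1]$. Then $\|\partial_x^kF_N\|_{L^2}\lesssim_kN^k$. By van der Corput's lemma and non-stationary phase,
\begin{equation}\label{Airy}
|\partial_x^kF_N(t,x)|\lesssim_kN^{k+\frac12}\begin{cases}(1+N^3\tau)^{-1/2}&\text{for all }x,\\ (1+N|x|+N^3\tau)^{-10}&\text{if }x\notin[2\tau N^2,13\tau N^2].\end{cases}
\end{equation}
Thus $F_N'(0)$ is a wave of bounded amplitude, spread over a length $N^2$, which focuses at time one. We first show that the nonlinearity does not prevent this.

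\begin{lemma}\label{L:focus}
Let $b$ be a Schwartz solution to \eqref{mKdV}, let $0<\alpha\leq1$, and let $w$ be the solution with data $b(0)+\alpha F_N(0)$. If $N$ is large enough, depending only on $b$, then
\[
\sup_{0\leq t\leq1}\|w-b-\alpha F_N\|_{L^2}\lesssim_b\alpha N^{-1}\log N.
\]
\end{lemma}

\begin{proof}
Put $G=\alpha F_N$, $W=b+G$, and $e=w-W$; constants may depend on $b$. By continuity, it suffices to prove the bound on any interval $[0,t_*]$ on which $\|e\|_{L^2}\leq N^{-3/4}$.

Conservation of energy gives $\|w'\|_{L^2}^2\leq\|G'\|_{L^2}^2+O(N)$. Hence
\[
\|(b+e)'\|_{L^2}^2=\|w'\|_{L^2}^2-\|G'\|_{L^2}^2+2\int(Gb''+G''e)\,dx\lesssim N^{5/4}.
\]
So $\|e\|_{L^\infty}^2\lesssim\|e\|_{L^2}\|e'\|_{L^2}\lesssim N^{-1/8}$.

From $\partial_te+e'''=2[(W+e)^3-b^3]'$, we obtain
\begin{equation}\label{energy}
\tfrac12\tfrac d{dt}\|e\|_{L^2}^2=\int2e\,(W^3-b^3)'+3(W^2)'e^2+2W'e^3\,dx.
\end{equation}
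By \eqref{Airy}, $\langle x\rangle^{-2}(|F_N|+|F_N'|)\lesssim\tau^{-1/2}(1+N^2\tau)^{-2}$. We use this for the terms that involve both $b$ and $G$, and the first bound in \eqref{Airy} for those involving only $G$. This gives
\begin{gather*}
\|(W^3-b^3)'\|_{L^2}\lesssim\alpha\gamma(\tau)\qtq{and}\|(W^2)'\|_{L^\infty}+\|W'\|_{L^\infty}\lesssim\tau^{-1/2}+\gamma(\tau),\\
\text{where}\quad\gamma(\tau):=\tau^{-1/2}(1+N^2\tau)^{-2}+N^2(1+N^3\tau)^{-1}.
\end{gather*}
As $\int_0^1\gamma\,d\tau\lesssim N^{-1}\log N$, $\|e\|_{L^\infty}\lesssim1$, and $e(0)=0$, the lemma follows from \eqref{energy} and Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ill}]
As $N\to\infty$, we have $F_N(1)\rightharpoonup0$ in $L^2$, while $F_N(1)^2$ converges to the Dirac mass at the origin. So in the setting of Lemma~\ref{L:focus},
\begin{equation}\label{gain}
\int\chi\,(w'+w^2)(1,x)\,dx\longrightarrow\int\chi\,(b'+b^2)(1,x)\,dx+\alpha^2.
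\end{equation}

Fix $n$ and set $\alpha_k=n^{-1}k^{-1/2}$. Let $w_0=0$, and let $w_k$ solve \eqref{mKdV} with
\[
w_k(0)=w_{k-1}(0)+\alpha_kF_{N_k}(0).
\]
By \eqref{gain}, we may choose $N_k\geq4N_{k-1}$ inductively, so that $\int\chi(w_k'+w_k^2)(1,x)\,dx$ increases by at least $\frac12\alpha_k^2$ at each step. As $\sum\alpha_k^2=\infty$, this integral exceeds $n$ for some $k$. We set $q_n:=w_k'+w_k^2$ for this $k$.

It remains to estimate $q_n(0)$. The intervals $[2N_i^2,13N_i^2]$ are disjoint, so \eqref{Airy} gives $\sum_i|F_{N_i}'(0,x)|\lesssim1$. Therefore, for $p>2$,
\[
\|w_k'(0)\|_{L^\infty}\lesssim n^{-1}\qtq{and}\sum_N\|P_Nw_k'(0)\|_{L^\infty}^p\lesssim\sum_i\alpha_i^p\lesssim_pn^{-p}.
\]
By \eqref{Airy} again, $w_i(0)^2-w_{i-1}(0)^2$ is $O((nN_i)^{-1})$ in $L^\infty$, and its frequency support lies in $[-4N_i,4N_i]$. Hence
\[
\sum_N\|P_N[w_k(0)^2]\|_{L^\infty}\lesssim\sum_i\frac{1+\log N_i}{nN_i}\lesssim n^{-1}.
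\]
This completes the proof.
\end{proof}

\begin{remark}
Take $b=0$ and $\alpha=N^{-\sigma}$ in Lemma~\ref{L:focus}, where $\sigma>0$. By \eqref{Airy}, the data of $q=w'+w^2$ are bounded in $C^\sigma$ and in $H^\sigma_\uloc$, uniformly in $N$. Let $g$ be the Schwartz function with $g'=-f$. The lemma gives
\[
\int q(1,x)\,N^{1/2}g(Nx)\,dx=(1+o(1))N^{1-\sigma}.
\]
Hence $\|q(1)\|_{H^s_\uloc}\gtrsim N^{s+1-\sigma}$ and $\|q(1)\|_{L^\infty}\gtrsim N^{\frac32-\sigma}$. So there is no a priori bound in $H^s_\uloc$ when $s>\sigma-1$, nor in $L^\infty$ when $\sigma<\frac32$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ben} C. Bennewitz, A proof of the local Borg--Marchenko theorem. Comm. Math. Phys. \textbf{218} (2001), 131--132.

\bibitem{BDGL} I. Binder, D. Damanik, M. Goldstein, and M. Luki\'c, Almost periodicity in time of solutions of the KdV equation. Duke Math. J. \textbf{167} (2018), 2633--2678.

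\bibitem{BS} J. L. Bona and J.-C. Saut, Dispersive blowup of solutions of generalized Korteweg--de Vries equations. J. Differential Equations \textbf{103} (1993), 3--57.

\bibitem{BK} T. Buckmaster and H. Koch, The Korteweg--de Vries equation at $H^{-1}$ regularity. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015), 1071--1098.

\bibitem{CCR} A. Chapouto, S. Correia, and J. P. Ramos, Gauge transform for the Korteweg--de Vries equation and well-posedness below the $H^{-1}$-scale. Preprint \texttt{arXiv:2601.15060}.

\bibitem{CKV} A. Chapouto, R. Killip, and M. Vi\c{s}an, Bounded solutions of KdV: uniqueness and the loss of almost periodicity. Duke Math. J. \textbf{173} (2024), 1227--1267.

\bibitem{DG} D. Damanik and M. Goldstein, On the existence and uniqueness of global solutions for the KdV equation with quasi-periodic initial data. J. Amer. Math. Soc. \textbf{29} (2016), 825--856.

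\bibitem{GRR} S. Grudsky, C. Remling, and A. Rybkin, The inverse scattering transform for the KdV equation with step-like singular Miura initial profiles. Preprint \texttt{arXiv:1412.2184}.

\bibitem{HG} B. Harrop-Griffiths, Large data local well-posedness for a class of KdV-type equations. Trans. Amer. Math. Soc. \textbf{367} (2015), 755--773.

\bibitem{KT} T. Kappeler and P. Topalov, Global wellposedness of KdV in $H^{-1}(\mathbb T,\mathbb R)$. Duke Math. J. \textbf{135} (2006), 327--360.

\bibitem{Kato} T. Kato, On the Cauchy problem for the (generalized) Korteweg--de Vries equation. Studies in applied mathematics, 93--128, Adv. Math. Suppl. Stud. \textbf{8}, Academic Press, New York, 1983.

\bibitem{KMV} R. Killip, J. Murphy, and M. Vi\c{s}an, Invariance of white noise for KdV on the line. Invent. Math. \textbf{222} (2020), 203--282.

\bibitem{KV} R. Killip and M. Vi\c{s}an, KdV is well-posed in $H^{-1}$. Ann. of Math. (2) \textbf{190} (2019), 249--305.

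\bibitem{KVZ} R. Killip, M. Vi\c{s}an, and X. Zhang, Low regularity conservation laws for integrable PDE. Geom. Funct. Anal. \textbf{28} (2018), 1062--1090.

\bibitem{Klaus} F. Klaus, Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$. Preprint \texttt{arXiv:2609.29147}.

\bibitem{KKL} F. Klaus, H. Koch, and B. Liu, Well-posedness for the KdV hierarchy. Preprint, 2023.

\bibitem{KKZ} X. Kong, S. Kotani, and S. Zhang, Global flows for the KdV hierarchy with initial conditions having no restriction on Schr\"odinger spectra. Preprint \texttt{arXiv:2611.29422}.

\bibitem{Kotani} S. Kotani, Construction of KdV flow: a unified approach. Preprint \texttt{arXiv:2107.05428}.

\bibitem{L1} T. Laurens, KdV on an incoming tide. Preprint \texttt{arXiv:2104.11748}.

\bibitem{L2} T. Laurens, Global well-posedness for $H^{-1}(\R)$ perturbations of KdV with exotic spatial asymptotics. Preprint \texttt{arXiv:2104.11346}.

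\bibitem{MMT} J. L. Marzuola, J. Metcalfe, and D. Tataru, Quasilinear Schr\"odinger equations I: Small data and quadratic interactions. Adv. Math. \textbf{231} (2012), 1151--1172.

\bibitem{Miura} R. M. Miura, Korteweg--de Vries equation and generalizations. I. J. Mathematical Phys. \textbf{9} (1968), 1202--1204.

\bibitem{MGK} R. M. Miura, C. S. Gardner, and M. D. Kruskal, Korteweg--de Vries equation and generalizations. II. J. Mathematical Phys. \textbf{9} (1968), 1204--1209.

\bibitem{Mol1} L. Molinet, A note on ill posedness for the KdV equation. Differential Integral Equations \textbf{24} (2011), 759--765.

\bibitem{Mol2} L. Molinet, Sharp ill-posedness results for the KdV and mKdV equations on the torus. Adv. Math. \textbf{230} (2012), 1895--1930.

\bibitem{Ouyang} Z. Ouyang, Unconditional uniqueness of KdV and mKdV Green solutions at low regularity. Preprint \texttt{arXiv:2611.09885}.

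\bibitem{Schippa} R. Schippa, Low-regularity well-posedness for dispersive equations with derivative nonlinearity and quasi-periodic initial data. Preprint \texttt{arXiv:2608.09470}.

\bibitem{Tsugawa} K. Tsugawa, Local well-posedness of the KdV equation with quasi-periodic initial data. SIAM J. Math. Anal. \textbf{44} (2012), 3412--3428.

\bibitem{Zhou} Y. Zhou, Uniqueness of weak solution of the KdV equation. Internat. Math. Res. Notices 1997, no. 6, 271--283.

\end{thebibliography}
\end{document}
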